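\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\bal}{bal}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Generic Ergodicity of Hamiltonian Flows on Hypersurfaces and of Conservative Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A closed energy hypersurface in $\R^{2n}$, or in any symplectic manifold, carries a Hamiltonian flow and an invariant Liouville measure. Is this flow ergodic for a typical hypersurface? KAM theory shows that in high regularity it need not be. We prove that it is ergodic for a typical hypersurface of class $C^2$, and we prove the corresponding statement for maps:
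\begin{itemize}
\item the flow on a $C^2$-generic closed connected energy hypersurface is ergodic, and in particular so is the geodesic flow of a $C^2$-generic Finsler metric;
\item a $C^2$-generic Hamiltonian on a closed symplectic manifold is ergodic on every component of almost every energy level; and
\item a $C^1$-generic volume-preserving or symplectic diffeomorphism of a closed connected manifold of dimension at least two is ergodic.
\end{itemize}
No hyperbolicity is assumed. The last statement extends the theorem of Oxtoby and Ulam from homeomorphisms to diffeomorphisms.
\end{abstract}

\section{Introduction}

There are two classical senses in which a typical conservative system might be chaotic. The weaker one is that it has a transverse homoclinic orbit. For geodesic flows this was established by Knieper and Weiss \cite{KW} on positively curved two-spheres, by Contreras \cite{Con} on all closed manifolds in the $C^2$ topology, and by Clarke \cite{Cl} on real-analytic convex surfaces in $\R^3$. The resulting horseshoe may have measure zero, so it gives no information about a typical orbit. The stronger sense is the ergodic hypothesis, which says that almost every orbit is equidistributed in its energy hypersurface.

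Oxtoby and Ulam \cite{OU} proved in 1941 that a generic volume-preserving homeomorphism is ergodic. KAM theory later showed that the analogous statement is false for sufficiently smooth Hamiltonians \cite{MM} and volume-preserving diffeomorphisms \cite{Yo}. Between these results lies the case of $C^1$ diffeomorphisms and $C^2$ Hamiltonians, where generic ergodicity has been obtained only in the presence of some hyperbolicity \cite{ABW,ACW}. Here we prove it in general.

\subsection{Main Results}

Let $(W,\omega)$ be a symplectic manifold of dimension $2n\ge4$, for example $\R^{2n}$ or a cotangent bundle. Let $\V$ be the set of $C^2$ functions $Q:W\to\R$ for which
\[
M(Q)=\{Q=0\}
\]
is a nonempty, compact, connected, regular level. With the Whitney $C^2$ topology, $\V$ is a Baire space. The Hamiltonian flow of $Q$ preserves $M(Q)$ and its normalised Liouville measure. Ergodicity of this flow depends only on the hypersurface $M(Q)$.

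\begin{theorem}\label{thm:hyp}
The functions $Q\in\V$ whose Hamiltonian flow is ergodic on $M(Q)$ form a dense $G_\delta$ subset of $\V$.
\end{theorem}

One can also treat almost all energies at once.

\begin{theorem}\label{thm:ham}
Suppose that $W$ is closed. There is a residual set of $Q\in C^2(W)$ with the following property: for Lebesgue almost every $E\in\R$, the Hamiltonian flow of $Q$ is ergodic on each connected component of $\{Q=E\}$.
\end{theorem}

The result for maps is as follows.

\begin{theorem}\label{thm:maps}
Let $M$ be a closed connected manifold of dimension at least two, with a smooth volume. Among the volume-preserving $C^1$ diffeomorphisms of $M$, with the $C^1$ topology, the ergodic ones form a dense $G_\delta$ set. If $M$ is symplectic, the same is true among the symplectic $C^1$ diffeomorphisms.
\end{theorem}

\begin{remark}
Our perturbations are localised in phase space. A change of a Riemannian metric acts on all directions above a point at once, and is not of this kind. Thus Theorem \ref{thm:hyp} applies to Finsler metrics (Corollary \ref{cor:finsler}), but it does not settle generic ergodicity among Riemannian metrics, or among the induced metrics studied in \cite{Cl}.
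\end{remark}

\subsection{Main Ideas of the Proof}

All three theorems follow from one perturbation theorem for return maps. Let $d\ge2$, and let $\Sigma$ be a disjoint union of finitely many copies of $(-4,4)^d$. Write $\Sigma_a$ for the union of their subcubes $[-a,a]^d$. The components of $\Sigma_1$ are called \emph{cores}. Distances $|x-y|$ are measured in the maximum norm, and are infinite between different copies. The closed ball of radius $t$ about $x$ is $B(x,t)$.

Let $m$ be a probability measure that is a positive multiple of Lebesgue measure on each copy, and let $f:\Sigma\to\Sigma$ be an invertible $m$-preserving map. A sequence $(x_i)$ is a \emph{$\delta$-pseudo-orbit} if for each $i$ there is a point $y$ with $|x_i-y|\le\delta$ and $|f(y)-x_{i+1}|\le\delta$.

\begin{definition}
The map $f$ is \emph{admissible} if there are $\delta>0$ and $\ell\in\mathbb{N}$ such that:
\begin{enumerate}
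\item[(A1)] every $\delta$-pseudo-orbit $x_0,\dots,x_{\ell-1}$ meets $\Sigma_1$; and
\item[(A2)] whenever the cores are divided into two nonempty classes, some core contains a nonempty open set $O$ such that every $\delta$-pseudo-orbit $x_0,\dots,x_{\ell-1}$ starting in $O$ meets a core of the other class.
\end{enumerate}
\end{definition}

These conditions hold for the return map of a flow to a large enough family of transverse cubes (Lemma \ref{lem:section}). No continuity of $f$ is required.

\begin{theorem}\label{thm:pert}
There are random smooth diffeomorphisms $\psi_J$ of $\Sigma$, defined for all large integers $J$, with the following properties.
\begin{enumerate}[(i)]
\item Each realisation of $\psi_J$ is a composition of at most $CJ$ time-one maps of divergence-free vector fields. These are supported in $\Sigma_{7/2}$ and have $C^1$ norm at most $CJ^{-4}$. If $d$ is even they may be chosen Hamiltonian, with Hamiltonians supported in $\Sigma_{7/2}$ and of $C^2$ norm at most $CJ^{-4}$.
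\item Let $f$ be admissible and let $u:\Sigma\to\R$ be bounded and measurable. Let $u_J^*$ be the limit of the Birkhoff averages of $u$ under $f\circ\psi_J$. Then
\[
\lim_{J\to\infty}\E\,\Big\|u^*_J-\int u\,dm\Big\|_{L^2(m)}^2=0 .
\]
\end{enumerate}
\end{theorem}

The perturbation is a composition $\psi_J=\xi\circ\chi\circ\zeta$ of three independent random maps. The factor $\chi$ is made of independent bumps of size $r=2^{-J}$. An orbit that does not return within $10r$ of its past meets new bumps at every step, so it behaves as if $\chi$ were chosen afresh each time. Choosing $\chi$ afresh defines a Markov chain. It is enough to show that this chain equidistributes before it makes such a close return.

Noise of size $r$ by itself may need time $r^{-2}$ to equidistribute, and $f$ may have many close returns. The other two factors remove these difficulties. The map $\xi$ has independent bumps at all dyadic scales between $r$ and $1/J$, and $\zeta$ is a sparse collection of bumps at one intermediate scale. There are three steps.
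\begin{enumerate}
\item The map $\xi$ makes close returns rare. The probability of a return to within distance $t$ in $n$ steps is at most $t^d\exp(C\log^2(nJ))$ (Proposition \ref{prop:returns}).
\item The map $\xi$ also amplifies the noise. After $J^{13}$ steps, the transition operator has Hilbert--Schmidt norm at most $\exp(C\log^2J)$ (Proposition \ref{prop:HS}). Hence there are few candidates for an almost invariant set.
\item The map $\zeta$ destroys each candidate with such high probability that it destroys all of them (Proposition \ref{prop:flux}).
\end{enumerate}
The chain then equidistributes in time $\exp(C\log^3J)$. By the first step, the probability of a return to within $10r$ during this time is at most $2^{-dJ}\exp(C\log^6J)$, which tends to zero.

\subsection{Comparison to Existing Results}

The topological counterpart of Theorem \ref{thm:maps} is known. Following the closing lemma of Pugh and Robinson \cite{PR}, Bonatti and Crovisier \cite{BC} proved that a $C^1$-generic volume-preserving diffeomorphism is transitive. The symplectic case is in \cite{ABC}, and the Hamiltonian case is in \cite{BFRV}. These arguments connect finitely many orbits at a time, and do not control a set of positive measure.

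The closest results on ergodicity are those of Avila, Bochi and Wilkinson \cite{ABW} and of Avila, Crovisier and Wilkinson \cite{ACW}. The first treats $C^1$-generic partially hyperbolic symplectic diffeomorphisms. The second shows that a $C^1$-generic volume-preserving diffeomorphism either is ergodic and nonuniformly hyperbolic, or has all Lyapunov exponents equal to zero almost everywhere. To our knowledge, generic ergodicity in the second alternative was open. By the theorem of Ma\~n\'e and Bochi \cite{Bo}, this is the alternative that occurs on every closed surface other than the torus.

For geodesic flows, the theorems of \cite{KW,Con,Cl} give positive topological entropy. They use smaller classes of perturbations than ours, and those of \cite{KW,Cl} hold in much stronger topologies. The transverse homoclinic orbits of \cite{Cl} are used by Clarke and Turaev \cite{CT} to find Arnold diffusion in convex billiards. Away from nonpositive curvature, results on Liouville measure mostly concern particular metrics. Examples are Katok's Finsler metrics \cite{Ka}, the Bernoulli metrics on products of spheres of Burns, Gedeon and Ruan \cite{BGR}, and the metrics of positive Liouville entropy near the round two-sphere of Liu, Liu, Ures and Zhang \cite{LLUZ}.

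\subsection{Novel Contributions of This Paper}

Several of our tools are borrowed. That a path which avoids its past sees a fixed random medium as fresh noise is the principle behind the work of Kesten and Papanicolaou \cite{KP}. Selecting a close pair of points on an orbit goes back to the closing lemma, and Kaloshin and Hunt \cite{KH} study close returns under random perturbations. Section \ref{sec:separation} combines Nash's $L^2$ method \cite{Na}, the trace method for random graphs \cite{BS}, and the separation of pairs of points that is familiar from stochastic flows \cite{DKK}. Section \ref{sec:flux} is a sprinkling argument in the sense of \cite{AKS}.

The difficulty specific to our problem is that one fixed perturbation is used at every iterate, on top of a map whose recurrence is unknown. We deal with this in two ways. First, we estimate close returns for cycles that may use a different transition kernel at each step. This class is closed under cutting a cycle at its closest pair and keeping the shorter half, so a cycle of length $n$ is reduced in only $\log_2n$ steps. Second, we show that nearby paths separate by conditioning on one of them and applying a Hardy inequality to the other. Both arguments use invariance of the measure in place of any information about the derivative of $f$.

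\subsection{Applications}

Theorem \ref{thm:hyp} applies to every $C^2$-open class of hypersurfaces. One such class is that of the closed hypersurfaces of $\R^{2n}$ with positive principal curvatures. Another consists of the unit cosphere bundles of $C^2$ Finsler metrics, which are not assumed to be reversible. These are the $C^2$ hypersurfaces of a cotangent bundle that meet each fibre transversely in a positively curved sphere about the origin. A third consists of graphs in the symplectisation of a contact manifold. Ergodicity is a $G_\delta$ property in each of these classes, by the argument in Section \ref{sec:generic}, so we obtain the following.

\begin{corollary}\label{cor:finsler}
On a closed connected manifold of dimension at least two, the geodesic flow of a $C^2$-generic Finsler metric is ergodic. On a closed connected manifold of dimension at least three with a contact form $\alpha$, the Reeb flow of $e^u\alpha$ is ergodic for $C^2$-generic $u$.
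\end{corollary}

Together with \cite{Bo}, Theorem \ref{thm:maps} shows that a $C^1$-generic area-preserving diffeomorphism of the sphere is ergodic and has zero metric entropy.

Section \ref{sec:geometry} constructs the sections and the perturbations. Sections \ref{sec:returns}, \ref{sec:separation} and \ref{sec:flux} carry out the three steps above. Section \ref{sec:generic} proves Theorem \ref{thm:pert} and deduces Theorems \ref{thm:hyp}--\ref{thm:maps}.

\section{Geometry and Perturbations}\label{sec:geometry}

\subsection{Sections of the Flow}

Consider a $C^1$ flow on a closed connected manifold $M$ of dimension $d+1$, preserving a probability measure $\mu$. Suppose that every orbit meets one of a given family of flow boxes. By this we mean charts $(t,x)\in\R\times\R^d$ in which the flow is translation in $t$ and $\mu$ is a constant multiple of $dt\,dx$. A \emph{transverse cube} is a set $\{t\}\times(\text{cube})$ with closure in such a box. We identify it with $(-4,4)^d$ by a translation and a homothety.

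\begin{lemma}\label{lem:section}
There is a finite union $\Sigma$ of transverse cubes, with disjoint closures, such that every orbit meets the interior of $\Sigma_1$. For any such $\Sigma$, the return time $\tau$ is bounded above and away from zero, and the first return map $f$ is admissible for the normalised flux measure $m$.
\end{lemma}

\begin{proof}
By compactness, there are finitely many compact discs $\{t\}\times D$ in the boxes whose union meets every orbit. We replace them by cubes, one disc at a time. For $x\in D$, a short orbit segment through $(t,x)$ meets the closures of the cubes already chosen in finitely many points. So there is a small cube centred at $x$, at a nearby height $t_x$, whose closure misses them. The interiors of the cores of finitely many of these cubes cover $D$ when projected along the flow. A small change makes their heights distinct. This produces $\Sigma$.

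The bounds on $\tau$ follow from compactness and disjointness. By compactness again, there is $t_1$ such that every orbit crosses the interior of $\Sigma_1$ at some time in $(1,t_1)$. Take $\ell$ with $(\ell-1)\inf\tau>t_1+1$. A $\delta$-pseudo-orbit of $\ell$ points defines a broken trajectory of duration greater than $t_1+1$, with at most $2\ell$ jumps of size at most $\delta$. As $\delta\to0$, any sequence of these has a subsequence converging to a true trajectory. That trajectory crosses the interior of $\Sigma_1$ transversely, so the broken trajectories near it also meet $\Sigma_1$. This proves (A1) for small $\delta$.

The saturations of the interiors of the cores are open, and they cover the connected manifold $M$. Hence, for each division of the cores into two classes, some orbit runs from the interior of a core in one class to the interior of a core in the other. Let $O$ be a small neighbourhood of its initial point. The same limiting argument gives (A2), after increasing $\ell$ and decreasing $\delta$.
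\end{proof}

\subsection{Random Perturbations}

Fix $\Sigma$ and $m$. We write $dx$ for $dm(x)$, and $\|\cdot\|_p$ for the norm of $L^p(m)$. Positive constants $c,C$ may depend on $\Sigma$, $m$ and $f$, but not on $J$, which is always assumed large. Put
\begin{equation}\label{eq:parameters}
\epsilon=J^{-4},\qquad r=2^{-J},\qquad \rho=e^{-\log^3J},\qquad \theta=J^{-15},\qquad T=\lceil\rho^{-7}\rceil .
\end{equation}
Let $\Sc$ be the set of powers of $2$ in $[r,1/J]$, and let $s_0=\max\Sc$.

Choose divergence-free vector fields $Y_v$ on $\R^d$, depending linearly on $v\in\R^d$, with compact support in $(-4,4)^d$ and equal to $v$ on $[-3,3]^d$. They are obtained by cutting off a primitive of the $(d-1)$-form dual to $v$. In the Hamiltonian case we cut off the linear Hamiltonian of $v$ instead.

The \emph{bump} with scale $s$, centre $z$ and parameter $v\in[-1,1]^d$ is the time-one map of $\epsilon s\,Y_v((x-z)/s)$. It is supported in $B(z,4s)$, and on $B(z,2s)$ it is the translation by $\epsilon sv$. It moves points by at most $C\epsilon s$, and its derivative is within $C\epsilon$ of the identity.

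A \emph{layer} of scale $s$ is a composition of bumps of scale $s$, one for each centre $z\in s\Z^d\cap[-3,3]^d$ in each cube of $\Sigma$. Their parameters are independent and uniform in $[-1,1]^d$. We compose them class by class, according to the class of $z$ modulo $9s\Z^d$. Bumps in one class have disjoint supports, so a layer is a composition of $9^d$ time-one maps.

Define three independent random maps as follows.
\begin{itemize}
\item $\xi$ is a composition of independent layers, one for each $s\in\Sc$, with the smaller scales acting first.
\item $\chi$ is a layer of scale $r$.
\item $\zeta$ is a layer of scale $\rho$ in which each bump is independently kept with probability $\theta$, and is otherwise replaced by the identity.
\end{itemize}
Set $\psi_J=\xi\circ\chi\circ\zeta$. Part (i) of Theorem \ref{thm:pert} is then clear. Since $J\epsilon\to0$, every partial composition of these bumps, taken in order, is $2$-Lipschitz. We omit the sign $\circ$ from now on.

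When $\xi$ or $\xi\chi$ is applied to a point, the point has moved by at most $C\epsilon s$ by the time any bump of scale $s$ acts. This gives two properties.
\begin{enumerate}
\item[(L)] \emph{Locality.} The points $\xi x$ and $\xi\chi x$ depend on the parameter of a bump of scale $s$ only if its centre is within $5s$ of $x$.
\item[(S)] \emph{Spreading.} Let $x\in\Sigma_1$, and take a bump of $\xi$ with scale $s$ and centre within $s$ of $x$. Given all other parameters, $\xi x$ has a density bounded by $C(\epsilon s)^{-d}$. The same holds for $\xi\chi x$ and a bump of $\chi$, with $s=r$.
\end{enumerate}
Indeed, in (S) the point is the image, under a fixed $m$-preserving map, of a uniform point in a cube of side $2\epsilon s$.

For a function $h$, let $D_\sigma h(y)$ be the average of $|h(y)-h(y')|^2$ over $y'\in B(y,\sigma)$. If $v,v'$ are independent and uniform in $[-1,1]^d$, then
\begin{equation}\label{eq:pair}
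\int_{B(z,a+\sigma)}\E\,|h(x+\sigma v)-h(x+\sigma v')|^2\,dx\ \ge\ c\int_{B(z,a)}D_\sigma h .
\end{equation}
This is because $B(y,\sigma)\cap B(y',\sigma)$ has volume at least $\sigma^d$ when $|y-y'|\le\sigma$.

\begin{lemma}\label{lem:variance}
Consider a bump of $\xi\chi$ with scale $s$, centre $z$ and parameter $v$, and fix all other parameters. Then for $g\in L^2$,
\[
\int_{B(z,2s)}\Var_v\big(g(\xi\chi x)\big)\,dx\ \ge\ c\,\E_v\int_{B(z,s)}D_{\epsilon s/2}(g\circ\xi\chi).
\]
\end{lemma}

\begin{proof}
Write $\xi\chi=\psi''\beta\psi'$, where $\beta$ is the bump in question. The map $\psi'$ preserves $m$ and moves points by at most $C\epsilon s$, so $\psi'B(z,2s)\supset B(z,3s/2)$. By \eqref{eq:pair}, the left side is at least $c\int_{B(z,5s/4)}D_{\epsilon s}(g\circ\psi'')$. For every $v$, the map $\beta\psi'$ preserves $m$, is $2$-Lipschitz, and sends $B(z,s)$ into $B(z,5s/4)$. Changing both variables by this map gives the result.
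\end{proof}

We shall use two Poincar\'e inequalities. Let $A\subset\Sigma_3$ be a cube of side $a\ge\sigma$, or a shell $\{y:a\le|y-x|\le4a\}$. The shell is connected because $d\ge2$. If $h_A$ is the mean of $h$ on $A$, then
\begin{equation}\label{eq:poincare}
\int_A|h-h_A|^2\le C(a/\sigma)^2\int_AD_\sigma h .
\end{equation}
For $U\subset\Sigma$, let $\bal(U)$ be the sum over all cores $\Gamma$ of $\min\{m(\Gamma\cap U),m(\Gamma\setminus U)\}$. Then for $\sigma\le1$,
\begin{equation}\label{eq:isoperimetric}
\bal(U)\le C\sigma^{-1}\int_{\Sigma_1}D_\sigma\one_U .
\end{equation}
To see these, tile the domain by equal cubes of side between $\sigma/4$ and $\sigma/2$. Two points in the same tile or in adjacent tiles are within distance $\sigma$. Now apply the discrete $\ell^2$ and $\ell^1$ Poincar\'e inequalities to the averages over the tiles.

\subsection{The Associated Markov Chains}\label{sec:chains}

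Fix an admissible $f$, with constants $\delta$ and $\ell$. A \emph{kernel} is a bounded measurable function $k\ge0$ on $\Sigma\times\Sigma$ such that
\[
\int k(x,y)\,dy\le1\quad\text{for all }x,\qquad\int k(x,y)\,dx\le1\quad\text{for all }y.
\]
It is \emph{stochastic} if equality holds throughout. The operator $g\mapsto\int k(\cdot,y)g(y)\,dy$ is a contraction of every $L^p$. We call $k$ a \emph{$t$-kernel} if $k(x,y)>0$ implies that the pair $x,y$ is a $t$-pseudo-orbit. Composing either variable with an $m$-preserving bijection that moves points by at most $t'$ turns a $t$-kernel into a $(t+t')$-kernel.

In order that all paths have densities, we work until Section \ref{sec:generic} with a stochastic $(\delta/4)$-kernel $k$ in place of $f$. \emph{All estimates are uniform in $k$.} At the end, $k$ will tend to $f$. Define
\[
p(x,y)=\E_\chi\,k(\xi\chi x,y),\qquad \tilde p(x,y)=p(\zeta x,y).
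\]
These are stochastic $\delta$-kernels, depending on $\xi$ and on $(\xi,\zeta)$ respectively. Let $P$ and $\tilde P$ be their operators, and let $p_n$ be the kernel of $P^n$. The \emph{$P$-chain} and the \emph{$\tilde P$-chain} are the corresponding stationary Markov chains, with $x_0$ distributed according to $m$. In both chains $\chi$ is chosen afresh at each step.

For a finite sequence of points, $\sep$ denotes the least distance between two terms with different indices. It is $\infty$ for a single point.

\section{Scarcity of Close Returns}\label{sec:returns}

For $1\le n\le T$, put $\delta_n=\delta/2-20s_0\log_2n$. By \eqref{eq:parameters}, $\delta_n\ge\delta/3$. Define
\[
Z_n=\sup\ \E\int_{\sep(x_0,\dots,x_{n-1})>10r}\ \prod_{i=0}^{n-1}k_i(\xi x_i,x_{i+1})\ dx_0\cdots dx_{n-1},\qquad x_n=x_0,
\]
where the supremum is over all nonrandom $\delta_n$-kernels $k_0,\dots,k_{n-1}$.

\begin{lemma}\label{lem:cycles}
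For $n\le T$ we have $Z_n\le\exp(C\log^2(nJ))$.
\end{lemma}

\begin{proof}
Split the domain of integration according to the largest $s\in\Sc$ with $\sep>10s$. For a given $s$, fix all layers of $\xi$ except that of scale $s$. Let $\bar k_i(x,y)$ be the average of $k_i(\xi x,y)$ over this layer. By (L), on the part of the domain under consideration, the $n$ factors depend on disjoint sets of parameters of the layer. The average of their product is therefore $\prod\bar k_i(x_i,x_{i+1})$. Each $\bar k_i$ is a kernel, and by (S),
\begin{equation}\label{eq:corebound}
\bar k_i(x,y)\le C(\epsilon s)^{-d}\qquad\text{for }x\in\Sigma_1 .
\end{equation}
Where the product is nonzero, the points form a periodic $(\delta/2+o(1))$-pseudo-orbit.

Suppose first that $s=s_0$. By (A1), some $x_i$ lies in $\Sigma_1$. Use \eqref{eq:corebound} for the factor $\bar k_i$. The remaining factors form an open path, and their integral is at most $1$. The contribution of this case is at most $Cn(\epsilon s_0)^{-d}$.

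Now suppose that $s<s_0$. Then two of the points are within $20s$ of each other, and there are at most $n^2$ choices for their indices. After a cyclic relabelling, they are $x_0$ and $x_l$ with $1\le l\le n/2$. Since $x_n=x_0$ is close to $x_l$, the arc $x_l,\dots,x_{n-1}$, repeated periodically, is a $\delta$-pseudo-orbit. By (A1) it contains a point of $\Sigma_1$. Of the conditions that define the domain, we retain only this one, the inequality $|x_l-x_0|\le20s$, and $\sep(x_0,\dots,x_{l-1})>10s$.

Fix $x_l$ and $x_0$, and integrate $\prod_{i\ge l}\bar k_i(x_i,x_{i+1})$ over $x_{l+1},\dots,x_{n-1}$. If $x_j\in\Sigma_1$, use \eqref{eq:corebound} for $\bar k_j$. The factors before it are then integrated in their second variables, and those after it in their first variables. Summing over $j$ gives the bound $Cn(\epsilon s)^{-d}$.

Next integrate over $x_l$. Choose $C_1$ such that every ball of radius $20s$ has measure at most $C_1s^d$, and put
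\begin{equation}\label{eq:jump}
k'_{l-1}(x,y)=\frac1{C_1s^d}\int_{B(y,20s)}k_{l-1}(x,y')\,dy' .
\end{equation}
This is a kernel. Since $\delta_n+20s\le\delta_l$, it is a $\delta_l$-kernel, as are $k_0,\dots,k_{l-2}$. What remains is $C_1s^d$ times the integral of the averaged kernels over cycles $x_0,\dots,x_{l-1}$ with $\sep>10s$, with $k'_{l-1}$ in place of $k_{l-1}$. By (L) again, this product of averages is the average of the product. Its expectation over the other layers therefore has integral at most $Z_l$.

The powers of $s$ cancel. Summing over the scales and the pairs of indices, we obtain
\[
Z_n\le Cn(\epsilon s_0)^{-d}+CJn^3\epsilon^{-d}\max_{l\le n/2}Z_l ,
\]
where the last term is absent for $n=1$. By induction, $Z_n\le(nJ)^{C(1+\log_2n)}$.
\end{proof}

\begin{proposition}\label{prop:returns}
Fix any realisation of $\zeta$, possibly the identity. Let $1\le n\le T$ and $r\le t\le200/J$. The probability that the $\tilde P$-chain satisfies
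\[
\sep(\zeta x_0,\dots,\zeta x_n)\le t,
\]
averaged over $\xi$, is at most $t^d\exp(C\log^2(nJ))$.
\end{proposition}

\begin{proof}
Let $\chi_i$ be the copy of $\chi$ used at step $i$, and put $y_i=\chi_i\zeta x_i$. Then $|y_i-\zeta x_i|\le r$. The sequence $(y_i)$ is a stationary chain with kernel $k'(\xi x,y)$, where
\[
k'(x,y)=\E_\chi\,k(x,\zeta^{-1}\chi^{-1}y).
\]
This is a $(\delta/4+o(1))$-kernel, and it does not depend on $\xi$.

On the event in question there are $i$ and $l\ge1$ with $|y_i-y_{i+l}|\le10t$. If $l$ is minimal, then $\sep(y_i,\dots,y_{i+l-1})>10t\ge10r$. For fixed $i$ and $l$, integrate over $y_{i+l}\in B(y_i,10t)$ as in \eqref{eq:jump}. This closes the path into a cycle of $\delta_l$-kernels, so the averaged probability is at most $Ct^dZ_l$. Now sum over $i$ and $l$, and apply Lemma \ref{lem:cycles}.
\end{proof}

\section{Separation of Nearby Orbits}\label{sec:separation}

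Put $L=J^{13}$. This section proves the following estimate.

\begin{proposition}\label{prop:HS}
$\displaystyle \E\iint p_L(x,y)^2\,dx\,dy\le\exp(C\log^2J)$.
\end{proposition}

The left side counts pairs of paths with the same endpoints. We fix the first path and the bumps that it meets, and show that the remaining bumps still spread out the second path.

\subsection{A Hardy Inequality}

Fix $s\in\Sc$ and a finite set $X\subset\Sigma$ with $\sep X>100s$. Define
\[
\mathcal{E}(h)=\int_{\Sigma_2}D_{\epsilon r/2}h+\sum_{t\in\Sc,\ t\le s}\ \int_{\Sigma_2\cap\{\dist(\cdot,X)>6t\}}D_{\epsilon t/2}h .
\]

\begin{lemma}\label{lem:hardy}
With a constant independent of $X$ and $s$,
\[
\int_{\Sigma_1}h^2\le CJ\epsilon^{-2}\mathcal{E}(h)+Cs^{-d}\|h\|_1^2 .
\]
\end{lemma}

\begin{proof}
Let $x\in X$ be within $32s$ of $\Sigma_1$. The ball $B(x,32s)$ is covered by the sets
\[
A_r=B(x,32r),\qquad A_t=\{y:8t\le|y-x|\le32t\}\quad(t\in\Sc,\ r<t\le s).
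\]
For $t>r$, the set $A_t$ is at distance greater than $6t$ from $X$. Put $e_x=\sum_t\int_{A_t}D_{\epsilon t/2}h$. The balls $B(x,32s)$ are disjoint, so $\sum_xe_x\le\mathcal{E}(h)$.

Let $h_t$ be the mean of $h$ on $A_t$. By \eqref{eq:poincare}, $\int_{A_t}|h-h_t|^2\le C\epsilon^{-2}e_x$. Since $m(A_t\cap A_{2t})\ge ct^d$, it follows that
\[
|h_t-h_{2t}|\le Ct^{-d/2}\epsilon^{-1}\sqrt{e_x}.
\]
Summing a geometric series gives $|h_t|\le|h_s|+Ct^{-d/2}\epsilon^{-1}\sqrt{e_x}$. There are at most $J$ scales, so
\[
\int_{B(x,32s)}h^2\le CJ\epsilon^{-2}e_x+Cs^d|h_s|^2\le CJ\epsilon^{-2}e_x+Cs^{-d}\Big(\int_{B(x,32s)}|h|\Big)^2 .
\]

The rest of $\Sigma_1$ is covered by cubes $A$ of a grid of side $s$, each at distance greater than $6s$ from $X$. On each of them \eqref{eq:poincare} gives
\[
\int_Ah^2\le C\epsilon^{-2}\int_AD_{\epsilon s/2}h+Cs^{-d}\Big(\int_A|h|\Big)^2.
\]
Adding all these inequalities proves the lemma.
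\end{proof}

\subsection{The Chain Conditioned on a Path}

Keep $s$ and $X$ as above. Call a bump of $\xi$ \emph{free} if its scale $t$ is at most $s$ and its centre is at distance greater than $5t$ from $X$. Call every bump of $\chi$ free as well. Give arbitrary values to the parameters of the other bumps, and let $\bar\E$ denote the average over the free parameters. Put
\[
\bar p(x,y)=\bar\E\,k(\xi\chi x,y).
\]
This is a stochastic $\delta$-kernel. Let $\bar P$ be its operator, and let $\bar p_n$ be the kernel of $\bar P^n$.

Among any $\ell$ consecutive points of a path there is one in $\Sigma_1$, by (A1). At that point (S) applies to $\chi$. Integrating the other factors as in Lemma \ref{lem:cycles}, we get the rough bound
\begin{equation}\label{eq:rough}
p_n\le C(\epsilon r)^{-d}\quad\text{and}\quad\bar p_n\le C(\epsilon r)^{-d}\qquad\text{for }n\ge\ell .
\end{equation}

\begin{lemma}\label{lem:heat}
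We have $\bar p_L(x,y)\le Cs^{-d}$ for all $x,y$. The constant is independent of $s$, $X$ and the fixed parameters.
\end{lemma}

\begin{proof}
Let $g\in L^2$, and put $g'=\int k(\cdot,y)g(y)\,dy$ and $h=g'\circ\xi\chi$. Then $\bar Pg=\bar\E h$, and $\|h\|_q\le\|g\|_q$ for $q=1,2$. Hence, with the variance taken over the free parameters,
\[
\int\Var h(x)\,dx\le\|g\|_2^2-\|\bar Pg\|_2^2 .
\]
This variance is at least the expected variance in any one free parameter. Apply Lemma \ref{lem:variance} to each free bump and add the results. Each point lies in at most $CJ$ of the balls $B(z,2t)$, and the balls $B(z,t)$ cover the domains in the definition of $\mathcal{E}$. So
\[
\bar\E\,\mathcal{E}(h)\le CJ\big(\|g\|_2^2-\|\bar Pg\|_2^2\big).
\]
By Jensen's inequality and Lemma \ref{lem:hardy},
\begin{equation}\label{eq:star}
\int_{\Sigma_1}(\bar Pg)^2\le CJ^{10}\big(\|g\|_2^2-\|\bar Pg\|_2^2\big)+Cs^{-d}\|g\|_1^2 .
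\end{equation}

Fix $y$, and let $g_n=\bar p_n(\cdot,y)$. Then $g_{n+1}=\bar Pg_n$ and $\|g_n\|_1=1$. By (A1),
\[
0\le g_{n+\ell}\le\sum_{i=1}^{\ell}\bar P^{\ell-i}\big(\one_{\Sigma_1}g_{n+i}\big).
\]
Take $L^2$ norms and apply \eqref{eq:star} to each term. This gives
\[
\|g_{n+\ell}\|_2^2\le CJ^{10}\big(\|g_n\|_2^2-\|g_{n+\ell}\|_2^2\big)+C_2s^{-d}.
\]
Thus the excess of $\|g_n\|_2^2$ over $C_2s^{-d}$ shrinks by a factor $1-cJ^{-10}$ every $\ell$ steps. By \eqref{eq:rough}, $\|g_\ell\|_2^2\le e^{CJ}$. For $n_0=J^{12}$ and $\Lambda=2C_2s^{-d}$, we conclude that
\[
\|\bar p_{n_0}(\cdot,y)\|_2^2\le\Lambda\qquad\text{for every }y.
\]

Finally, let $M_n=\sup\bar p_n$. By the Cauchy--Schwarz inequality,
\[
\bar p_{n+n_0}(x,y)\le\|\bar p_n(x,\cdot)\|_2\,\|\bar p_{n_0}(\cdot,y)\|_2\le\sqrt{M_n\Lambda}.
\]
So an upper bound for $\log(M_n/\Lambda)$ is halved every $n_0$ steps. We have $\log(M_{n_0}/\Lambda)\le CJ$ by \eqref{eq:rough}, and $L=Jn_0$. Therefore $M_L\le2\Lambda$.
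\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:HS}]
The \emph{type} of a path $\mathbf{x}=(x_0,\dots,x_L)$ is the largest $s\in\Sc$ such that $\sep(x_0,\dots,x_{L-1})>100s$. It is $0$ if there is no such $s$. The weight of the path is $w(\mathbf{x})=\prod_{i<L}p(x_i,x_{i+1})$. Write $p_L=\sum_sp^{(s)}$, where $p^{(s)}$ is the contribution of the paths of type $s$. Then $p_L^2\le(J+1)\sum_s(p^{(s)})^2$, and
\begin{equation}\label{eq:twopaths}
\E\iint(p^{(s)})^2=\int_{\text{type }s}\E\big[w(\mathbf{x})\,p^{(s)}(x_0,x_L)\big]\,d\mathbf{x}.
\end{equation}

Let $s\ne0$. Fix $\mathbf{x}$ of type $s$, and take $X=\{x_0,\dots,x_{L-1}\}$. By (L), $w(\mathbf{x})$ does not depend on the free parameters. If $\mathbf{y}$ is any path of type $s$, the factors of $w(\mathbf{y})$ depend on disjoint sets of free parameters, because free bumps have scale at most $s$. Hence $\bar\E\,w(\mathbf{y})=\prod\bar p(y_i,y_{i+1})$. Integrating over $\mathbf{y}$ and using Lemma \ref{lem:heat}, we find
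\[
\bar\E\,p^{(s)}(x_0,x_L)\le\bar p_L(x_0,x_L)\le Cs^{-d}.
\]
So \eqref{eq:twopaths} is at most $Cs^{-d}$ times the averaged probability that the $P$-chain has type $s$.

For $s=s_0$ this is at most $CJ^d$. For $s<s_0$, a path of type $s$ has $\sep\le200s$. Its probability is at most $s^d\exp(C\log^2J)$, by Proposition \ref{prop:returns} with $\zeta$ equal to the identity. For type $0$, the probability is at most $r^d\exp(C\log^2J)$, and $p^{(0)}\le C(\epsilon r)^{-d}$ by \eqref{eq:rough}. In all cases \eqref{eq:twopaths} is at most $\exp(C\log^2J)$.
\end{proof}

\section{Absence of Almost Invariant Sets}\label{sec:flux}

The \emph{flux} of a measurable set $A$ is
\[
\Phi(A)=\|\tilde P\one_A-\one_A\|_1 .
\]
It is the probability that the $\tilde P$-chain enters or leaves $A$ in a given step.

\begin{lemma}\label{lem:balanced}
For every $A$ we have $\min\{m(A),1-m(A)\}\le C\big(\bal(A)+\Phi(A)\big)$.
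\end{lemma}

\begin{proof}
Call a core \emph{full} if $A$ occupies more than half of it, and \emph{empty} otherwise. Let $Z$ consist of the points of full cores outside $A$ and the points of empty cores inside $A$. Then $m(Z)=\bal(A)$. Except on an event of probability at most $\ell(\bal(A)+\Phi(A))$, the points $x_0,\dots,x_{\ell-1}$ of the chain avoid $Z$ and lie on one side of $A$.

If both kinds of core occur, then by (A2) every path starting in $O$ belongs to this event. If all cores are full, then by (A1) so does every path starting outside $A$. If all are empty, so does every path starting in $A$. Only finitely many sets $O$ are involved, and the lemma follows.
\end{proof}

We need two standard concentration inequalities; see \cite{McD}. If $S$ is a sum of independent variables with values in $[0,b]$, then
\begin{equation}\label{eq:chernoff}
\mathbb{P}(S\le\E S/2)\le\exp(-\E S/8b).
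\end{equation}
If $Y$ is a function of independent variables, and changing the $i$th variable changes $Y$ by at most $b_i$, then
\begin{equation}\label{eq:mcdiarmid}
\mathbb{P}(Y\le\E Y-t)\le\exp\Big(-2t^2\Big/\sum b_i^2\Big).
\end{equation}

\begin{proposition}\label{prop:flux}
Let $\eta>0$. With probability $1-o(1)$ in $(\xi,\zeta)$, every measurable set $A$ with $\eta\le m(A)\le1-\eta$ satisfies $\Phi(A)>\rho^2$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $\eta$. Put $K=JL=J^{14}$. By Propositions \ref{prop:returns} and \ref{prop:HS} and Markov's inequality, there is $N=\exp(C\log^2J)$ such that, with probability $1-o(1)$ in $\xi$,
\begin{equation}\label{eq:goodxi}
\iint p_L^2\le N,\qquad \mathbb{P}\big(\sep(x_0,\dots,x_K)\le8\rho\big)\le N\rho^d\quad\text{for the $P$-chain}.
\end{equation}
Fix such a $\xi$. Note that $\rho N J^{a}\to0$ for every fixed $a$.

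\medskip\noindent\emph{Step 1: a finite list of sets.}
By \eqref{eq:goodxi}, at most $4N$ singular values of $P^L$ exceed $1/2$. So $P^L$ is the sum of an operator of rank at most $4N$ and one of norm at most $1/2$. Taking the $J$th power, $P^K$ is within $2^{-J}$ in norm of an operator of rank at most $4NJ$. The same holds for its adjoint $P^{*K}$.

Cover a bounded ball in a space of dimension at most $8NJ$ by balls of radius $2^{-J}$. We obtain a family $\mathcal{A}$ of at most $\exp(CNJ^2)$ sets such that every measurable $A$ has some $A'\in\mathcal{A}$ with
\begin{equation}\label{eq:net}
\|P^K(\one_A-\one_{A'})\|_2+\|P^{*K}(\one_A-\one_{A'})\|_2\le C2^{-J}.
\end{equation}
This family does not depend on $\zeta$. To each $A'\in\mathcal{A}$ associate the sets
\[
U=\{P^K\one_{A'}>1/2\},\qquad V=\{P^{*K}\one_{A'}>1/2\}.
\]
By Lemma \ref{lem:balanced}, there is $c_1>0$ such that any set $A$ violating the proposition has $\bal(A)\ge2c_1$. Call $A'$ \emph{relevant} if $\bal(U)\ge c_1$.

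\medskip\noindent\emph{Step 2: paths through one bump.}
Let $\beta_z$ be the bump of scale $\rho$ with centre $z$, and let $B_z=B(z,4\rho)$. Let $\kappa_z=1$ if $\beta_z$ is kept in $\zeta$, and $\kappa_z=0$ otherwise. Each point lies in at most $9^d$ of the balls $B_z$.

Define a measure $\nu_z$ on paths $(x_{-K},\dots,x_K)$ as follows. The point $x_0$ is distributed according to $m|_{B_z}$. The past is generated from $x_0$ by $P^*$, and the future is generated independently from $\beta_zx_0$ by $P$. We say that the path \emph{visits} a set if the set contains $\beta_zx_0$ or one of the $x_i$.

Fix a relevant $A'$, and put
\begin{gather*}
G_z=\{x\in B_z:\one_V(x)\ne\one_U(\beta_zx)\},\qquad a_z=m(G_z),\qquad S=\sum_za_z,\\
a_{zz'}=\nu_z\{x_0\in G_z\text{ and the path visits }B_{z'}\}\qquad(z'\ne z).
\end{gather*}
A path visits at most $CK$ balls. Also, under $\sum_z\nu_z$, each of its $2K+2$ points has distribution at most $9^dm$. Therefore
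\begin{equation}\label{eq:rows}
\sum_{z'}a_{zz'}\le CKa_z\le CK\rho^d,\qquad\sum_za_{zz'}\le CK\rho^d .
\end{equation}
Define
\[
Y=\frac19\sum_z\kappa_za_z-\sum_{z\ne z'}\kappa_z\kappa_{z'}a_{zz'} .
\]

\medskip\noindent\emph{Step 3: a lower bound for $Y$.}
Let $\sigma=\epsilon\rho$. On $B(z,2\rho)$ we have $\beta_zx=x+\sigma v$. If $\one_U(x+\sigma v)\ne\one_U(x+\sigma v')$, then one of these two values differs from $\one_V(x)$. So \eqref{eq:pair} and \eqref{eq:isoperimetric} give
\[
\E S\ge c\sum_z\int_{B(z,\rho)}D_\sigma\one_U\ge c\,\sigma\bal(U)\ge c\,\epsilon\rho .
\]
The $a_z$ are independent and at most $C\rho^d$. By \eqref{eq:chernoff}, $S\ge c\epsilon\rho$ except with probability $\exp(-c\epsilon\rho^{1-d})$.

Now fix the parameters of the bumps, and regard $Y$ as a function of the $\kappa_z$. Since $K\theta\to0$, \eqref{eq:rows} gives $\E Y\ge\theta S/10$. Changing $\kappa_z$ changes $Y$ by at most
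\[
b_z=a_z+\sum_{z'}(a_{zz'}+a_{z'z}).
\]
By \eqref{eq:rows}, $b_z\le CK\rho^d$ and $\sum_zb_z\le CKS$. So \eqref{eq:mcdiarmid} shows that $Y\ge\theta S/20$, except with probability $\exp(-c\theta^2S/(K^2\rho^d))$.

Because $d\ge2$, the total probability of failure for a given $A'$ is at most $2\exp(-J^{-C}\rho^{-1})$. This is much smaller than $1/\#\mathcal{A}$. Hence, with probability $1-o(1)$,
\begin{equation}\label{eq:Y}
Y\ge c\,\theta\epsilon\rho\qquad\text{for every relevant }A'\in\mathcal{A}.
\end{equation}
The union $H$ of the balls $B_z$ with $\kappa_z=1$ has expected measure at most $C\theta$. So we may also assume that $K\,m(H)\le J^{-1/2}$.

\medskip\noindent\emph{Step 4: conclusion.}
Suppose that $\eta\le m(A)\le1-\eta$ and $\Phi(A)\le\rho^2$. Choose $A'$ as in \eqref{eq:net}. The functions $P\one_A$ and $\tilde P\one_A$ agree outside $H$, so
\[
\|P^K\one_A-\one_A\|_1\le K\big(\rho^2+m(H)\big)=o(1).
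\]
It follows that $m(U\triangle A)=o(1)$. Thus $A'$ is relevant.

Let $x_0\in G_z$. Suppose that $P^{*K}\one_A(x_0)$ and $P^K\one_A(\beta_zx_0)$ are within $1/6$ of the corresponding values for $A'$. Then one of them exceeds $1/3$ and the other is at most $2/3$. Given $x_0$, the past and the future are independent under $\nu_z$. So $x_{-K}$ and $x_K$ lie on opposite sides of $A$ with conditional probability at least $1/9$. By \eqref{eq:net} and Chebyshev's inequality, the points $x_0$ for which the supposition fails have measure at most $C4^{-J}$, summed over all $z$.

For $\kappa_z=1$, call a path \emph{clean} if it visits no other ball $B_{z'}$ with $\kappa_{z'}=1$, and $x_i\notin B_z$ for all $i\ne0$. Along a clean path, $\zeta x_0=\beta_zx_0$ and $\zeta x_i=x_i$ for $i\ne0$. So on clean paths, $\nu_z$ coincides with the law of the $\tilde P$-chain. The sets of clean paths for different $z$ are disjoint. By \eqref{eq:goodxi}, the paths that have $x_i\in B_z$ for some $i\ne0$ have $\nu_z$-measure at most $CN\rho^d$, summed over all $z$. Consequently, for the $\tilde P$-chain,
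\[
2K\,\Phi(A)\ \ge\ \mathbb{P}\big(\one_A(x_{-K})\ne\one_A(x_K)\big)\ \ge\ Y-CN\rho^d-C4^{-J}.
\]
By \eqref{eq:Y} and $d\ge2$, the right side is at least $c\,\theta\epsilon\rho$. This contradicts $\Phi(A)\le\rho^2$ for large $J$.
\end{proof}

\section{Generic Ergodicity}\label{sec:generic}

\subsection{Proof of Theorem \ref{thm:pert}}

It remains to prove (ii). We may assume that $0\le u\le1$. Put $u_0=u-\int u\,dm$, and fix $\eta>0$.

\medskip\noindent\emph{Equidistribution of the chain.}
Let $(\xi,\zeta)$ be as in Proposition \ref{prop:flux}. For $n\ge\rho^{-6}$, put $g=\frac1n\sum_{i<n}\tilde P^iu$. Then $\|g-\tilde Pg\|_\infty\le1/n$, so for the $\tilde P$-chain
\[
\E|g(x_0)-g(x_1)|^2=2\langle g,g-\tilde Pg\rangle\le2/n .
\]
It follows that
\[
\int_0^1\Phi(\{g>t\})\,dt=\E|g(x_0)-g(x_1)|\le2\rho^3 .
\]
Hence the set of $t$ with $\eta\le m\{g>t\}\le1-\eta$ has length at most $2\rho$. The $L^1$ distance from $g$ to its median equals $\int_0^1\min\{m\{g>t\},m\{g\le t\}\}\,dt$, and so is at most $\eta+2\rho$. Since $\int g=\int u$, we obtain
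\[
\Big\|\frac1n\sum_{i<n}\tilde P^iu_0\Big\|_1\le2\eta+4\rho\qquad(n\ge\rho^{-6}).
\]
Expanding the square, and using $T\ge\rho^{-7}$, we get
\begin{equation}\label{eq:variance}
\E\Big(\frac1T\sum_{i<T}u_0(x_i)\Big)^2\le\frac2{T^2}\sum_{n=1}^T\Big\langle u_0,\sum_{i<n}\tilde P^iu_0\Big\rangle\le C\eta+o(1).
\end{equation}
The other pairs $(\xi,\zeta)$ have probability $o(1)$. So \eqref{eq:variance} also holds after averaging over $(\xi,\zeta)$.

\medskip\noindent\emph{Fixing the noise.}
Now choose $\chi$ once, and consider the stationary chain with kernel $k(\psi_Jx,y)$. Given $(\xi,\zeta)$, and averaged over $\chi$, its paths have density
\[
\E_\chi\prod_{i<T}k(\xi\chi\zeta x_i,x_{i+1}).
\]
If $\sep(\zeta x_0,\dots,\zeta x_T)>10r$, the factors are independent by (L). The density then equals $\prod\tilde p(x_i,x_{i+1})$. So this law agrees with that of the $\tilde P$-chain on such paths. Both are probability measures, so they give the same mass to the remaining paths. By Proposition \ref{prop:returns}, the average of this mass over $(\xi,\zeta)$ is at most
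\[
(10r)^d\exp\big(C\log^2(TJ)\big)\le2^{-dJ}\exp(C\log^6J)=o(1).
\]
Therefore the bound $C\eta+o(1)$ in \eqref{eq:variance} holds, on average over $\psi_J$, for the chain with kernel $k(\psi_Jx,y)$. The term $o(1)$ is uniform in $k$.

\medskip\noindent\emph{Removing the kernel.}
Partition $\Sigma$ into cubes of diameter less than $\delta/4$, and let $R(x)$ be the one containing $x$. Take
\[
k(x,y)=\frac{m\big(R(x)\cap f^{-1}R(y)\big)}{m(R(x))\,m(R(y))}.
\]
This is a stochastic $(\delta/4)$-kernel. As the mesh tends to zero, its operator converges strongly in $L^2$ to $g\mapsto g\circ f$. The second moment in \eqref{eq:variance} is a finite sum of correlations, so for fixed $J$ we may pass to the limit. This gives
\[
\E\,\Big\|\frac1T\sum_{i<T}u_0\circ(f\psi_J)^i\Big\|_2^2\le C\eta+o(1).
\]
The function $u_J^*-\int u\,dm$ is the orthogonal projection of this average onto the invariant functions, so it satisfies the same bound. Since $\eta$ is arbitrary, the theorem follows. \qed

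\subsection{Proof of Theorem \ref{thm:hyp}}

Let $\varphi$ be a continuous function of compact support on $W$. For $Q\in\V$, let $\phi^t_Q$ be the flow on $M(Q)$ and $\mu_Q$ its Liouville probability measure. Let $\varphi^*$ be the limit of the time averages of $\varphi$. Put
\[
\Delta_\varphi(Q)=\Big\|\varphi^*-\int\varphi\,d\mu_Q\Big\|_{L^1(\mu_Q)}=\inf_{t>0}\Big\|\frac1t\int_0^t\varphi\circ\phi^s_Q\,ds-\int\varphi\,d\mu_Q\Big\|_{L^1(\mu_Q)} .
\]
For fixed $t$ the last norm is continuous in $Q$. So the set $\{\Delta_\varphi<\eta\}$ is open. The flow is ergodic if and only if $\Delta_\varphi(Q)=0$ for all $\varphi$ in a countable uniformly dense family. Thus ergodicity is a $G_\delta$ property. By Baire's theorem, it remains to approximate each smooth $Q\in\V$ by functions for which $\Delta_\varphi$ is arbitrarily small.

Near each point of $M(Q)$ there are Darboux coordinates $(t,E,x)\in\R\times\R\times\R^d$, with $d=2n-2$, in which $Q=E$ and the flow is translation in $t$. Apply Lemma \ref{lem:section} with these flow boxes, obtaining $\Sigma$, $f$ and $\tau$. Take $t_0>0$ so small that the boxes swept out by the closed cubes in time $[0,t_0]$ are disjoint, and measure $t$ from $\Sigma$ in each of them.

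By Theorem \ref{thm:pert}(i), $\psi_J$ is the composition of the time-one maps of Hamiltonians $h_1,\dots,h_q$, with $q\le CJ$ and $\|h_i\|_{C^2}\le CJ^{-4}$. Let $\lambda$ be a smooth function supported in $(0,1)$ with integral $1$. Put
\[
h(t,x)=\sum_{i=1}^q\frac q{t_0}\,\lambda\Big(\frac{qt}{t_0}-i+1\Big)h_i(x).
\]
The flow of $h$ from time $0$ to time $t_0$ is $\psi_J$, and $\|h\|_{C^2}\le Cq^3J^{-4}\le C/J$. Let $\vartheta(E)$ be a fixed cutoff with small support, equal to $1$ near $0$. Define
\begin{equation}\label{eq:QJ}
Q_J=E+\vartheta(E)\,h(t,x)
\end{equation}
in the boxes, and $Q_J=Q$ elsewhere. Then $Q_J\to Q$ in $\V$, uniformly over all realisations.

Inside a box, $M(Q_J)$ is the graph $E=-h(t,x)$. There $\dot t=1$, the point $x$ follows the flow of $h$, and the Liouville measure is a constant multiple of $dt\,dx$. Hence the flow of $Q_J$ has return map $f\circ\psi_J$ to $\Sigma$, and return time $\tau\circ\psi_J$. Put
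\[
u(x)=\int_0^{\tau(x)}\varphi(\phi_Q^sx)\,ds.
\]
The integral of $\varphi$ over one return of the perturbed flow is $u\circ\psi_J+o(1)$, uniformly on $\Sigma$.

The maps $\psi_J$ preserve $m$ and tend uniformly to the identity. Approximating by continuous functions, we see that $u\circ\psi_J\to u$ and $\tau\circ\psi_J\to\tau$ in $L^1$, uniformly over all realisations. On $\Sigma$, the time average $\varphi^*$ is the ratio of the Birkhoff averages of the return integral and of the return time. By Theorem \ref{thm:pert}(ii) and the lower bound on $\tau$, it converges in $L^1(\mathbb{P}\times m)$ to the constant $\int u\,dm/\int\tau\,dm$. Since $\tau$ is also bounded above,
\begin{equation}\label{eq:Delta}
\E\,\Delta_\varphi(Q_J)\to0 .
\end{equation}
For each $J$, choose a realisation for which $\Delta_\varphi(Q_J)$ is at most its expectation. \qed

\subsection{Proof of Theorem \ref{thm:ham}}

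Morse functions are open and dense in $C^2(W)$. For such a function $Q$, the finitely many critical levels have volume zero. At any other point $x$, let $\bar\varphi_Q(x)$ be the Liouville average of $\varphi$ over the component of the energy level through $x$. If $Q'\to Q$, then $\bar\varphi_{Q'}\to\bar\varphi_Q$ almost everywhere. As before, it follows that
\[
\Delta'_\varphi(Q)=\|\varphi^*-\bar\varphi_Q\|_{L^1(W)}
\]
is upper semicontinuous. If it vanishes for a countable dense family of $\varphi$, the conclusion of the theorem follows from the coarea formula. So we need only make $\Delta'_\varphi$ small near a given smooth Morse function $Q$.

For a regular value $E_0$, construct boxes as above on each component of $\{Q=E_0\}$. The condition that every orbit meets the interior of $\Sigma_1$ is open. So the same boxes serve for all energies in an interval about $E_0$. Given $\eta>0$, choose finitely many disjoint open intervals $I_j$ on each of which one family of boxes serves. Choose them, together with compact subintervals $I'_j$, so that the complement of $Q^{-1}(\bigcup I'_j)$ has volume less than $\eta$.

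Make the perturbation \eqref{eq:QJ} on each component of each $Q^{-1}(I_j)$, with $\vartheta$ supported in $I_j$ and equal to $1$ near $I'_j$. For large $J$, the perturbed level of any energy $E'\in I_j'$ is given in the boxes by $E=E'-h(t,x)$. Its components have the same Liouville mass as before, so the levels with other energies still fill a volume less than $\eta$.

The law of $\psi_J$ does not depend on the return map. Hence \eqref{eq:Delta} holds on every component of every level with energy in $\bigcup I_j'$. By Fubini's theorem and dominated convergence in the energy,
\[
\limsup_{J\to\infty}\E\,\Delta'_\varphi(Q_J)\le2\eta\sup|\varphi| .
\]
Since $\eta$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm:maps}}

Both spaces of diffeomorphisms are Baire spaces. Define $\Delta_\varphi(g)$ as above, using Birkhoff averages under $g$. It is again upper semicontinuous, so it suffices to make it small near a given $g$.

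Consider the suspension flow of $g$, on $M\times[0,1]$ with $(x,1)$ identified with $(g(x),0)$. As flow boxes, use products of $(0,1)$ with smooth charts of $M$ in which the volume is standard. In the symplectic case use Darboux charts. Lemma \ref{lem:section} gives a section $\Sigma$ consisting of cubes of $M$ placed at heights in $(0,1)$. Number them $1,\dots,b$ in order of height.

Let $\psi^{(i)}$ be the restriction of $\psi_J$ to the $i$th cube, extended to $M$ by the identity. In the symplectic case take the Hamiltonian version of $\psi_J$. Put
\[
g_J=g\circ\psi^{(b)}\circ\dots\circ\psi^{(1)} .
\]
Then $g_J$ is volume-preserving, or symplectic, and $g_J\to g$ in the $C^1$ topology.

Modify the suspension flow so that it jumps from $x$ to $\psi_Jx$ whenever it reaches a point $x\in\Sigma$. Its return map to $\Sigma$ is $f\circ\psi_J$, and its return map to $M\times\{0\}$ is $g_J$. Let $\lambda(t)$ be a continuous function with integral $1$, supported between $0$ and the height of the lowest cube. The time average of $\lambda(t)\varphi(x)$ along this flow is the Birkhoff average of $\varphi$ under $g_J$. The argument leading to \eqref{eq:Delta} now gives $\E\,\Delta_\varphi(g_J)\to0$. \qed

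\end{document}
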